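\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmkk}[thm]{Remark}
\newtheorem{hypp}[thm]{Hypotheses}
\newcommand{\Tg}{T_{\mathrm{gel}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\allowdisplaybreaks

\begin{document}

\title{Blow-up and Gelation in the Continuous Coagulation Equation with Multiple Fragmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule \vskip 8pt
\begin{quote}
{\small {\bf Abstract} For coagulation kernels comparable to $x^\alpha y^\beta+x^\beta y^\alpha$, where $\alpha,\beta\le 1<\alpha+\beta$, and for bounded (possibly zero) fragmentation rates, every weak solution is shown to start losing mass exactly when its moments blow up. Solutions with a finite initial second moment are therefore unique up to the gelation time. From that time on the mass decreases strictly, and the way it decreases determines the tail of the size distribution. The picture changes for every fragmentation rate $x^\gamma$ with $0<\gamma<\alpha+\beta-1$: some solutions blow up and never lose mass, and the mass cannot go on decreasing for ever. The main new tool is a Harnack inequality for the lost mass.}
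\end{quote}

\noindent{\bf Keywords:} Coagulation; Multiple fragmentation; Gelation; Blow-up; Uniqueness; Harnack inequality
\vskip 10pt \hrule

\section{Introduction}\label{s:intro}

Let $f(x,t)\ge0$ be the density at time $t$ of particles of size $x>0$ which merge in pairs and break up spontaneously. It obeys the coagulation equation with multiple fragmentation
\begin{align}\label{cfe}
\frac{\partial f(x,t)}{\partial t}={}&\frac12\int_0^xK(x-y,y)f(x-y,t)f(y,t)\,dy-\int_0^\infty K(x,y)f(x,t)f(y,t)\,dy\nonumber\\
&+\int_x^\infty b(x,y)S(y)f(y,t)\,dy-S(x)f(x,t),
\end{align}
with
\begin{equation}\label{in}
f(x,0)=f_0(x)\ge0 .
\end{equation}
Here $K$ is the coagulation kernel, the selection rate $S(y)$ is the rate at which a particle of size $y$ breaks, and $b(\cdot,y)$ is the size distribution of its fragments. Smoluchowski's equation is the case $S=0$. We write
\[
M_p(t)=\int_0^\infty x^pf(x,t)\,dx,\qquad M=M_1,\qquad \varrho=M(0).
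\]
The mass $M$ is formally constant. If $K$ is homogeneous of degree $\lambda>1$, however, two things may happen in finite time: the higher moments may diverge, and mass may escape to infinite size. The corresponding \emph{blow-up time} and \emph{gelation time} are
\[
T_p=\sup\Big\{T\ge0:\ \sup_{[0,T]}M_p<\infty\Big\},\qquad \Tg=\inf\{t\ge0:\ M(t)<\varrho\}.
\]
In the physical theory of the sol-gel transition the two times are identified. It is also expected there that the loss of mass never stops once it has started, and that it is carried by a tail of order $x^{-(\lambda+3)/2}$, see \cite{HEZ,vDE,Ley}.

The mathematical theory has mostly treated the two times separately. On the one hand, solutions to Smoluchowski's equation are unique and conserve mass as long as a suitable moment is bounded \cite{No99,FL}. On the other hand, global weak solutions exist, as shown for \eqref{cfe} by Giri, Lauren\c{c}ot and Warnecke \cite{GLW}, and $\Tg$ is finite for large classes of kernels \cite{Jeon,La00,EMP,ELMP,AIM,Fo}. Escobedo, Mischler and Perthame \cite{EMP} also obtained time-integrated estimates which agree with the exponent $(\lambda+3)/2$ on intervals where mass is lost, and local solutions with this tail are constructed in \cite{EV}. These results do not exclude an interval of time in which the moments are infinite, uniqueness is unknown, and no mass has yet been lost. Nor do they exclude that gelation pauses. Both questions are settled for $K(x,y)=xy$ by generating functions, see \cite{NZ} and its references, and the first one also for approximately multiplicative and bilinear kernels \cite{No00,HP}. All these kernels have degree two. We know of no published answer for general kernels of degree $1<\lambda<2$, even when $S=0$.

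The aim of this paper is to answer both questions for all degrees $\lambda\in\,]1,2]$. The answers turn out to depend on whether $S$ is bounded. Only bounds on the coefficients are needed.

\begin{hypp}\label{hyp}
The functions $K$, $S$ and $b$ are measurable and non-negative.

\smallskip\noindent
(H1) $K$ is symmetric, and there are $k_0,k_1>0$ and $0<\alpha\le\beta\le1$ with $\lambda:=\alpha+\beta>1$ such that
\[
K(x,y)\le k_1(1+x)^\alpha(1+y)^\beta\ \text{ for }0<x\le y,\qquad K(x,y)\ge k_0x^\alpha y^\beta\ \text{ for }1\le x\le y .
\]
(H2) $S(x)\le k_2(1+x)^\gamma$ for some $k_2\ge0$ and $\gamma\in[0,\lambda-1[$.

\smallskip\noindent
(H3) $b(x,y)=0$ for $x>y$, and $\int_0^yxb(x,y)\,dx=y$ and $\int_0^yb(x,y)\,dx\le N<\infty$ for $y>0$.
\end{hypp}

Let $X$ be the space $L^1(]0,\infty[,(1+x)dx)$, with norm $\|\cdot\|$ and positive cone $X^+$. We always assume that $f_0\in X^+\setminus\{0\}$. Weak solutions are understood in the sense of Definition~\ref{def} below. The main result is the following.

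\begin{thm}\label{t:sharp}
Suppose that (H1)--(H3) hold with $\gamma=0$, and let $f$ be any weak solution to \eqref{cfe}-\eqref{in}.
\begin{itemize}
\item[(i)] If $M_p(0)<\infty$ for some $p\ge\lambda$, then $T_p=\Tg>0$. When this time is finite, there are $c,C_p>0$ such that $c\,(\Tg-t)^{-1}\le M_p(t)\le(\Tg-t)^{-C_p}$ for all $t<\Tg$ close to $\Tg$.
\item[(ii)] If $M_2(0)<\infty$, then all weak solutions with initial condition $f_0$ have the same gelation time and coincide up to that time.
\item[(iii)] The mass $M$ is strictly decreasing on $[\Tg,\infty[$, and $M_\lambda(t)=\infty$ for every $t\ge\Tg$.
\end{itemize}
\end{thm}

Since fragmentation with $\gamma<\lambda-1$ is of lower order than coagulation at large sizes, one might expect the same for all $S$ satisfying (H2). This is false for the standard coefficients
\begin{equation}\label{power}
K(x,y)=x^\alpha y^\beta+x^\beta y^\alpha,\qquad S(x)=x^\gamma,\qquad b(x,y)=\frac{\eta+2}{y}\Big(\frac xy\Big)^\eta\quad(0<x<y),
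\end{equation}
however small $\gamma>0$ is.

\begin{thm}\label{t:fail}
Let the coefficients be given by \eqref{power} with $0<\alpha\le\beta\le1$, $0<\gamma<\lambda-1$ and $\eta\ge0$.
\begin{itemize}
\item[(i)] There is $t_\infty>0$, depending only on $\alpha,\beta,\gamma,\eta$, with the following property. If the mass of a weak solution is non-increasing, then it is constant and positive for $t\ge t_\infty\varrho^{\gamma/(\lambda-1-\gamma)}$. When $2\gamma<\lambda-1$, this applies to every weak solution.
\item[(ii)] For every $\phi\in X^+\setminus\{0\}$ with a finite third moment, there are $\mu>0$ and a weak solution with $f_0=\mu\phi$ such that $T_2<\infty$ and $\Tg=\infty$.
\end{itemize}
\end{thm}

Theorem~\ref{t:sharp}~(iii) rests on an inequality of Harnack type, which bounds the mass lost in the recent past by the mass that will be lost in the near future. We put
\[
e(h)=h^{(\lambda-1-\gamma)/\gamma}\ \text{ if }\gamma>0,\qquad e(h)=0\ \text{ if }\gamma=0 .
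\]

\begin{thm}\label{t:harnack}
Suppose that (H1)--(H3) hold. There are $H,C>0$, depending only on $\varrho$ and the constants in (H1)--(H3), such that every weak solution satisfies
\[
M(t-h)-M(t)\le H\big(M(t)-M(t+h)\big)+Ce(h)\qquad\text{for }0<h\le\min\{1,t/2\}.
\]
\end{thm}

The last result describes the tail $G(t,R)=\int_R^\infty xf(x,t)\,dx$. We write $A\asymp B$ when $A/B$ stays between two positive constants in the limit indicated.

\begin{thm}\label{t:tail}
Under the assumptions of Theorem~\ref{t:sharp}, let $\Tg<\infty$.
\begin{itemize}
\item[(i)] Whenever $\Tg\le s<t$, we have $\int_s^tG(\tau,R)^2d\tau\asymp R^{1-\lambda}$ as $R\to\infty$.
\item[(ii)] For every $t\ge\Tg$ and $\kappa>0$,
\[
M(t)-M(t+h)\asymp h^\kappa\ \ (h\downarrow0)\quad\Longleftrightarrow\quad G(t,R)\asymp R^{-(\lambda-1)\kappa/(1+\kappa)}\ \ (R\to\infty).
\]
\item[(iii)] If $M_p(0)<\infty$ for some $p>\lambda$, there are $\kappa_1,\kappa_2>0$ such that $h^{\kappa_1}\le\varrho-M(\Tg+h)\le h^{\kappa_2}$ for all small $h>0$.
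\end{itemize}
\end{thm}

A density of order $x^{-(\lambda+3)/2}$ has a tail $G$ of order $R^{(1-\lambda)/2}$. By (i), this law holds in the mean square on every time interval after gelation. By (ii) with $\kappa=1$, it holds at each single time at which $M$ has a finite non-zero derivative. At $t=\Tg$, (ii) is the relation between critical exponents which is usually derived from a self-similar ansatz \cite{vDE,Ley}.

We now specify the notion of solution. Let $Q(f)$ denote the right-hand side of \eqref{cfe}. By (H1)--(H3), $Q$ maps bounded subsets of $X$ into bounded subsets of $L^1=L^1]0,\infty[$.

\begin{defn}\label{def}
A weak solution to \eqref{cfe}-\eqref{in} is a function $f:[0,\infty[\,\to X^+$, continuous in $L^1$ and locally bounded in $X$, such that, for all $t\ge0$,
\[
f(t)=f_0+\int_0^tQ(f(s))\,ds\ \text{ in }L^1\qquad\text{and}\qquad M(t)\le\varrho .
\]
\end{defn}

Such solutions are constructed in \cite[Theorem~1.2 and Lemma~2.1]{GLW} when $\beta<1$ and, in addition to (H1)--(H3),

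\smallskip\noindent
\emph{(H4) there is $\vartheta\in[0,1[$ such that, for each $R\ge1$, the function $y^{-\vartheta}S(y)b(x,y)$ is bounded on $\{x<R<y\}$ and the family $\{S(y)b(\cdot,y):0<y<R\}$ is uniformly integrable.}

\smallskip\noindent
The case $\beta=1$ is added in Corollary~\ref{c:exist}. Hypothesis (H1) holds for $x^\alpha y^\beta+x^\beta y^\alpha$ and for $[(1+x)(1+y)]^{\lambda/2}$, $1<\lambda\le2$. Hypotheses (H2)--(H4) hold for the coefficients \eqref{power} with $0<\gamma<\lambda-1$ and $\eta\ge0$, see \cite[Section~1]{GLW}. They also hold, with $\gamma=0$, for $S=0$ or $S(x)=\min\{1,x\}$ and the same $b$.

\begin{rmkk}
The restriction $\gamma<\lambda-1$ is natural. Stronger fragmentation yields mass-conserving solutions \cite{ELMP}, and for the balanced case $\gamma=\lambda-1$ we refer to \cite{La19,Van}. We do not determine the value of the exponent $\kappa$ at $t=\Tg$, nor prove that it exists, and we do not address uniqueness after $\Tg$.
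\end{rmkk}

Let us outline the proofs. A mass $\omega$ carried by particles of size $R$ evolves on the time scale $R^{1-\lambda}/\omega$. In Sections~\ref{s:trunc} and~\ref{s:forward} we show that a fixed fraction of it is lost within a multiple of that time, unless fragmentation acts faster. The starting point is a localized form of the $L^2$ estimate of \cite{EMP}; for related dyadic arguments see \cite{Jeon,AIM,Fo}. Read in the opposite direction, this bounds the tail of any solution which conserves mass, and for $\gamma=0$ the bound is just strong enough to propagate moments. In Section~\ref{s:backward} we show that mass passing through a range of sizes leaves a fixed fraction of itself behind. An idea of this kind was used for random graph processes by Riordan and Warnke \cite{RW}. Combined with a weighted maximum argument of the type familiar from elliptic and parabolic regularity theory, it gives Theorem~\ref{t:harnack}. Theorems~\ref{t:sharp} and~\ref{t:tail} are proved in Section~\ref{s:bounded}, and Theorem~\ref{t:fail} in Section~\ref{s:unbounded}. The solution which blows up without gelation is found at the threshold of global regularity, as is done for the semilinear heat equation in \cite{NST,GV}.

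\section{Harnack inequality}\label{s:harnack}

In this section (H1)--(H3) hold and $f$ is a weak solution. We set
\[
\nu=\lambda-1,\qquad\theta=\nu-\gamma,\qquad\text{so that}\qquad0<\theta\le\nu\le\alpha\le1 .
\]
Unless otherwise stated, $c$ and $C$ are positive constants depending only on $\varrho$ and the constants in (H1)--(H3).

\subsection{Truncated moments}\label{s:trunc}

Let $m_t(dx)=xf(x,t)\,dx$. Consider a bounded measurable function $\varphi$ and a number $\varphi_\infty$ such that $x(\varphi(x)-\varphi_\infty)$ is bounded. Testing \eqref{cfe} with the latter function, we find that $\int\varphi\,dm_t-\varphi_\infty M(t)$ is locally Lipschitz continuous and that
\begin{equation}\label{weak}
\frac d{dt}\Big(\int\varphi\,dm_t-\varphi_\infty M(t)\Big)=\cC_t[\varphi]-\cF_t[\varphi]\qquad\text{for a.e. }t,
\end{equation}
where
\begin{align*}
\cC_t[\varphi]&=\iint\frac{\varphi(x+y)-\varphi(x)}{y}\,K(x,y)\,m_t(dx)\,m_t(dy),\\
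\cF_t[\varphi]&=\int\frac{S(y)}y\int_0^y\big(\varphi(y)-\varphi(x)\big)\,x\,b(x,y)\,dx\,m_t(dy).
\end{align*}
Both terms are non-negative if $\varphi$ is non-decreasing. For $R\ge1$ we define
\[
\chi_R(x)=\min\Big\{1,\frac{1+x}R\Big\},\qquad\psi_R=\chi_R^\alpha,\qquad V(t,R)=\int\psi_R\,dm_t,
\]
and
\[
W(t,R)=V(t,R)+R^{-\theta},\qquad U(t,R)=\sup_{1\le\rho\le R}\rho^\nu V(t,\rho).
\]
Then $G\le V\le\varrho$, and $V(t,R)$ decreases to zero as $R\to\infty$. In particular $M$, being the supremum of the continuous functions $M-V(\cdot,R)$, is lower semicontinuous.

\begin{lem}\label{l:op}
For $t\ge0$, $R\ge1$ and $r>0$ we have
\begin{align}
\cC_t[\chi_R^r]&\le C_r\,U(t,R)\int\chi_R^r\,dm_t,\label{op1}\\
\cC_t[\chi_R]&\le CR^\nu V(t,R)^2,\label{op2}\\
\cF_t[\psi_R]&\le CR^\gamma V(t,R),\label{op3}\\
\big(V(t,R)-V(t,2R)\big)^2&\le CR^{-\nu}\cC_t[\psi_{4R}]+CR^{-2\nu}.\label{op4}
\end{align}
\end{lem}

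\begin{proof}
Let $\varphi=\chi_R^r$, $z=\max\{x,y\}$ and $u=\min\{x,y\}$. The difference $\varphi(x+y)-\varphi(x)$ vanishes if $1+x\ge R$. Otherwise it is at most $C_r\varphi(z)y/(1+z)$. This follows from the mean value theorem if $y\le1+x$, and from $\varphi(x+y)\le2^r\varphi(y)$ if $y>1+x$. By (H1),
\[
\cC_t[\varphi]\le C_r\int\varphi(z)(1+z)^{\beta-1}\int_{\{1+u\le\rho(z)\}}(1+u)^\alpha\,m_t(du)\,m_t(dz),\qquad\rho(z)=\min\{1+z,R\}.
\]
The inner integral is at most $\rho(z)^\alpha V(t,\rho(z))$, and $(1+z)^{\beta-1}\rho(z)^\alpha\le\rho(z)^\nu$. This gives \eqref{op1}. The inner integral is also at most $R^\alpha V(t,R)$, and $\chi_R(z)(1+z)^{\beta-1}\le R^{\beta-1}\psi_R(z)$. This gives \eqref{op2}.

The integrand of $\cF_t[\psi_R]$ with respect to $m_t(dy)$ is at most $k_2R^\gamma\psi_R(y)$ if $1+y\le R$. If $1+y>R$, only the sizes $x<R$ contribute, and (H3) bounds it by $k_2(1+y)^\gamma\min\{1,NR/y\}\le CR^\gamma$. Hence \eqref{op3} holds.

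Finally, for $1\le x\le y\le2R-1$ we have $\psi_{4R}(x+y)-\psi_{4R}(x)\ge c(y/R)^\alpha$ and $K(x,y)/y\ge cx^\alpha R^{\beta-1}$. The product of these bounds is at least $cR^\nu\psi_R(x)\psi_R(y)$. Thus $\cC_t[\psi_{4R}]\ge cR^\nu A^2$ with $A=\int_1^{2R-1}\psi_R\,dm_t$. Since $V(t,R)-V(t,2R)\le A+\varrho(2/R)^\alpha$ and $\alpha\ge\nu$, we obtain \eqref{op4}.
\end{proof}

\begin{lem}\label{l:basic}
Let $0\le s\le t$, $R\ge1$ and $Y=\int_s^tR^\nu W(\tau,R)^2d\tau$. Then
\begin{align}
W(s,R)&\le W(t,R)+M(s)-M(t)+CY,\label{b1}\\
M(s)-M(t)&\le V(s,R)+CY,\label{b2}\\
\int_s^tW(\tau,R)^2d\tau&\le CR^{-\nu}\big(M(s)-M(t)+V(t,R)\big)_++C(t-s)R^{-2\theta}.\label{b3}
\end{align}
In particular,
\begin{equation}\label{b4}
Y\le C\big[(M(s)-M(t))_++W(t,R)\big]\qquad\text{if }(t-s)R^\gamma\le1 .
\end{equation}
\end{lem}

\begin{proof}
Inequality \eqref{b1} follows from \eqref{weak} with $\varphi=\psi_R$ and from \eqref{op3}, since $R^\gamma V\le R^\nu W^2$. Inequality \eqref{b2} follows from \eqref{weak} with $\varphi=\chi_R\le\psi_R$ and from \eqref{op2}.

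Let $D=(M(s)-M(t)+V(t,R))_+$ and $R_j=2^jR$, and let $v$ be the norm of $V(\cdot,R)$ in $L^2]s,t[$. By \eqref{weak}, \eqref{op3} and the monotonicity of $V$ in $R$,
\[
\int_s^t\cC_\tau[\psi_{4R_j}]\,d\tau\le D+CR_j^\gamma\sqrt{t-s}\;v .
\]
We write $V(\cdot,R)=\sum_{j\ge0}(V(\cdot,R_j)-V(\cdot,R_{j+1}))$ and use Minkowski's inequality and \eqref{op4} to get
\[
v\le C\sum_{j\ge0}\Big(R_j^{-\nu}D+R_j^{-\theta}\sqrt{t-s}\;v+R_j^{-2\nu}(t-s)\Big)^{1/2}.
\]
The $j$-th term is at most $2^{-j\theta/2}$ times the first one. Squaring and using Young's inequality gives \eqref{b3}. Then \eqref{b4} follows because $R^{\nu-2\theta}=R^\gamma R^{-\theta}$.
\end{proof}

\subsection{Forward estimates}\label{s:forward}

We first bound the tail at a given time by the mass which is lost afterwards.

\begin{lem}\label{l:forward}
Let $s\ge0$, $h>0$ and $\delta=\sup_{t\in[s,s+h]}(M(s)-M(t))$. Then
\[
W(s,R)\le C\Big(\delta+\frac{R^{-\nu}}h+R^{-\theta}\Big)\qquad\text{for all }R\ge1 .
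\]
\end{lem}

\begin{proof}
Replacing $h$ by $\min\{h,R^{-\gamma}\}$, we may assume that $hR^\gamma\le1$. Put
\[
Z(t)=W(s,R)+\int_s^tR^\nu W(\tau,R)^2d\tau .
\]
By \eqref{b1} and \eqref{b4}, there is $C_0$ such that $Z(t)\le C_0(\delta+W(t,R))$ on $[s,s+h]$. If $W(s,R)\le2C_0\delta$, we are done. Otherwise $Z(t)\le2C_0W(t,R)$, so that $Z'\ge R^\nu Z^2/(4C_0^2)$ a.e. in $[s,s+h]$. Integration gives $1/Z(s)\ge hR^\nu/(4C_0^2)$.
\end{proof}

Definition~\ref{def} does not require $M$ to be monotone. The next lemma is a substitute.

\begin{lem}\label{l:mono}
If $0<t-s\le1$, then $M(t)\le M(s)+Ce(t-s)$. In particular, $M$ is non-increasing if $2\gamma<\nu$.
\end{lem}

\begin{proof}
Let $h=t-s$ and let $R\ge1$ satisfy $hR^\gamma\le1$. We claim that
\begin{equation}\label{claim}
M(\tau)\le M(s)+CR^{-\nu}/h\qquad\text{for some }\tau\in[s+h/2,t[\,.
\end{equation}
We may assume that $M\ge M(s)$ on this interval. There, by \eqref{b4}, the positive function $Y(\tau)=\int_s^\tau R^\nu W(\cdot,R)^2$ satisfies $Y\le CW(\cdot,R)$, that is, $Y'\ge cR^\nu Y^2$. Hence $Y(s+3h/4)\le CR^{-\nu}/h$. Consequently there is $\tau\in[s+h/2,s+3h/4]$ with $W(\tau,R)\le CR^{-\nu}/h$, and \eqref{claim} follows from \eqref{b1} on $[s,\tau]$.

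If $\gamma>0$, we take $R=h^{-1/\gamma}$, so that $R^{-\nu}/h=e(h)$. If $\gamma=0$, we take $R$ so large that $R^{-\nu}/h\le\varepsilon h$ for a given $\varepsilon>0$. We apply \eqref{claim} again on $[\tau,t]$, and so on. The length of the interval is at least halved at each step, so the errors are bounded by a geometric series. We obtain $\tau_j\to t$ with $M(\tau_j)\le M(s)+Ce(h)+C\varepsilon h$. The first assertion follows by lower semicontinuity. If $2\gamma<\nu$, then $e(h)=o(h)$, and the second assertion follows by subdividing $[s,t]$.
\end{proof}

\subsection{Backward estimates}\label{s:backward}

We now bound the mass lost before a given time by the tail at that time. The first step shows that mass cannot leave a range of sizes completely.

\begin{lem}\label{l:persist}
Let $c_*=1/(4k_1+k_2)$. If $0\le s\le t$, $R\ge1$ and $\int_s^tR^\nu W(\tau,R)\,d\tau\le c_*$, then
\[
\int\psi_R(x)\exp\big(-2(1+x/R)\big)\,m_s(dx)\le V(t,R).
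\]
\end{lem}

\begin{proof}
For $\tau\in[s,t]$ put
\[
p(\tau)=1+\frac1{c_*}\int_\tau^tR^\nu W(\cdot,R)\in[1,2],\qquad\varphi_\tau(x)=\psi_R(x)\exp\big(-p(\tau)(1+x/R)\big),
\]
and $I(\tau)=R^\nu W(\tau,R)\int(1+x/R)\varphi_\tau\,dm_\tau$. Since $\psi_R$ is non-decreasing, $\varphi_\tau(x+y)\ge\varphi_\tau(x)\exp(-2y/R)$, and so
\[
\frac{\varphi_\tau(x+y)-\varphi_\tau(x)}y\ge-\frac{2\varphi_\tau(x)}{\max\{y,R\}} .
\]
By (H1) and $1+x\le R(1+x/R)$,
\[
K(x,y)\le k_1R^\lambda\Big(1+\frac xR\Big)\psi_R(y)\max\Big\{1,\frac{1+y}R\Big\}\le2k_1R^\nu\Big(1+\frac xR\Big)\psi_R(y)\max\{y,R\}.
\]
Therefore $\cC_\tau[\varphi_\tau]\ge-4k_1I(\tau)$. Next, $S(x)\le k_2R^\gamma(1+x/R)$ and $R^\gamma\le R^\nu W$, so that $\cF_\tau[\varphi_\tau]\le\int S\varphi_\tau\,dm_\tau\le k_2I(\tau)$.

The test function $x\varphi_\tau(x)$ depends smoothly on $p(\tau)$ in $L^\infty$, the function $p$ is Lipschitz continuous, and $f$ is locally Lipschitz continuous in $L^1$. The product rule and \eqref{weak} thus give
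\[
\frac d{d\tau}\int\varphi_\tau\,dm_\tau=\frac{I(\tau)}{c_*}+\cC_\tau[\varphi_\tau]-\cF_\tau[\varphi_\tau]\ge0,
\]
and the lemma follows.
\end{proof}

\begin{lem}\label{l:backward}
There are $q,\ell_0\in\,]0,1]$, depending only on $\varrho$ and the constants in (H1)--(H3), with the following property. Let $s\ge0$, $0<\ell\le\ell_0$, $t=s+\ell$ and $\delta>0$, and assume that
\begin{equation}\label{ass}
e(\ell)\le q\delta\qquad\text{and}\qquad W(t,R)\le q\Big(\delta+\frac{R^{-\nu}}\ell\Big)\ \text{ for all }R\ge1 .
\end{equation}
Then $M(s+\ell/2)-M(t)\le8\delta$.
\end{lem}

\begin{proof}
We shall choose $a\in\,]0,1[$, then $L\ge1$, and finally $q\le a/2$. We set $\ell_0=\min\{1,a/\varrho\}$.

Let $g(r)=(M(s+r)-M(t))_+$ for $0<r\le\ell$, and assume for contradiction that $g(\ell/2)>8\delta$. Pick $d\in\,]0,\ell]$ such that $d^2g(d)\ge\frac12\sup_rr^2g(r)$, and put $\omega=g(d)\le\varrho$. Then $d^2\omega\ge\ell^2\delta$, and
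\begin{equation}\label{pick}
d\omega\ge\ell\delta,\qquad\omega\ge\delta,\qquad g(r)\le2\omega d^2/r^2\ \text{ for }0<r\le\ell .
\end{equation}
Define $R\ge1$ by $R^\nu=a/(d\omega)$. From \eqref{ass} and \eqref{pick} we get
\begin{equation}\label{small}
\ell R^\gamma\le\ell R^\nu W(t,R)\le2q\le a,\qquad\text{and hence}\qquad W(t,R)\le\frac{2q}a\,\omega\le\omega .
\end{equation}

\emph{Step 1.} We estimate $\Theta=\int_{s+d/2}^tR^\nu W(\tau,R)\,d\tau$. Let $r_j=2^{j-1}d$ for those $j\ge0$ for which this number is less than $\ell$. By \eqref{b4}, \eqref{pick} and \eqref{small},
\[
\int_{s+r_j}^tR^\nu W(\tau,R)^2d\tau\le C\big(4^{-j}\omega+W(t,R)\big).
\]
The Cauchy--Schwarz inequality on each interval $[s+r_j,s+\min\{2r_j,\ell\}]$ gives
\[
\Theta\le C\sum_j\Big(r_jR^\nu\big(4^{-j}\omega+W(t,R)\big)\Big)^{1/2}\le C\sum_j\Big(2^{-j}a+\frac{r_j}\ell\,a\Big)^{1/2}\le C\sqrt a .
\]

\emph{Step 2.} Let $W^*$ be the supremum of $W(\cdot,R)$ over $[s+d/2,t]$. By \eqref{b1}, \eqref{pick} and \eqref{small}, $W^*\le9\omega+C\Theta W^*$. For small $a$ we deduce that $W^*\le18\omega$, and thus that $\int_{s+d/2}^tR^\nu W(\cdot,R)^2\le C\sqrt a\,\omega$. For $\tau\in J=[s+d/2,s+d]$, Lemma~\ref{l:mono} and \eqref{ass} give
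\[
M(\tau)-M(t)\ge\omega-Ce(\ell)\ge(1-Ca)\omega .
\]
By \eqref{b2}, it follows that $V(\tau,R)\ge(1-C\sqrt a)\omega$. We now fix $a$ so small that the above applies and
\begin{equation}\label{step2}
\Theta\le c_*\qquad\text{and}\qquad V(\tau,R)\ge\omega/2\ \text{ for all }\tau\in J .
\end{equation}

\emph{Step 3.} By \eqref{small}, $\ell R^{-2\theta}=(\ell R^\gamma)R^{-\nu}R^{-\theta}\le R^{-\nu}\omega$. Applying \eqref{b3} on $[s+d/2,t]$ with $LR$ in place of $R$, we therefore find
\[
\int_JV(\tau,LR)^2d\tau\le C(LR)^{-\nu}\omega+C\ell(LR)^{-2\theta}\le CL^{-\theta}\,\frac{d\,\omega^2}a .
\]
We fix $L$ so large that this forces $V(\tau,LR)\le\omega/4$ for some $\tau\in J$. For this $\tau$, \eqref{step2} yields $\int_0^{LR}\psi_R\,dm_\tau\ge\omega/4$. By Lemma~\ref{l:persist} on $[\tau,t]$,
\[
V(t,R)\ge\exp(-2-2L)\,\omega/4 .
\]
This contradicts \eqref{small} if $q<a\exp(-2-2L)/8$.
\end{proof}

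\subsection{Harnack inequality}

\begin{proof}[Proof of Theorem~\ref{t:harnack}]
Fix $h\in\,]0,1]$ and put $\Delta(t)=(M(t)-M(t+h))_++e(h)$. By Lemma~\ref{l:mono},
\begin{equation}\label{almost}
M(\tau)\ge M(t+h)-Ce(h)\qquad\text{for }\tau\in[t,t+h].
\end{equation}
Distinguishing between $hR^\gamma\le1$ and $hR^\gamma>1$, we see that $R^{-\theta}\le R^{-\nu}/h+e(h)$. Lemma~\ref{l:forward} then provides $C_1\ge1$ such that
\[
W(t,R)\le C_1\big(\Delta(t)+R^{-\nu}/h\big)\qquad\text{for all }t\ge0,\ R\ge1 .
\]
Fix an integer $n\ge2\max\{C_1/q,1/\ell_0\}$. Then \eqref{ass} holds with $\ell=2h/n$ and any $\delta>C_1\Delta(t)/q$. By Lemma~\ref{l:backward},
\begin{equation}\label{onestep}
M(t-h/n)-M(t)\le C\Delta(t)\qquad\text{for }t\ge2h/n .
\end{equation}
Now let $t\ge2h$, and put $t_j=t-jh/n$ and $D_j=(M(t_j)-M(t+h))_++e(h)$ for $0\le j\le n$. By \eqref{almost}, $\Delta(t_j)\le CD_j$, so \eqref{onestep} at time $t_j$ gives $D_{j+1}\le CD_j$ for $j<n$. As $n$ is fixed, $D_n\le CD_0$. Finally, \eqref{almost} with $\tau=t$ shows that $M(t-h)-M(t)\le CD_n$ and $D_0\le M(t)-M(t+h)+Ce(h)$.
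\end{proof}

We record a by-product which is needed below.

\begin{cor}\label{c:holder}
There is $\kappa_0>0$ such that $|M(t)-M(t+h)|\le C(h/h_0)^{\kappa_0}$ for $0<h\le h_0:=\min\{1,t\}$. Moreover, $M$ is continuous on $[0,\infty[$.
\end{cor}

\begin{proof}
Let $g(h)=M(t)-M(t+h)\le\varrho$. Theorem~\ref{t:harnack} at time $t+h$ gives $g(h)\le\frac H{H+1}g(2h)+Ce(h)$ for $h\le h_0$. Choose $\kappa_0>0$ such that $2^{\kappa_0}H<H+1$ and $e(h)\le h^{\kappa_0}$ on $]0,1]$. Iterating until $2^jh>h_0$, we obtain the upper bound on $g$. The lower bound is Lemma~\ref{l:mono}. Continuity at $t=0$ follows from $M\le\varrho$ and lower semicontinuity.
\end{proof}

\section{Bounded selection rates}\label{s:bounded}

\subsection{Blow-up time}

The two lemmas of this subsection hold for every $\gamma\in[0,\nu[$. We put $U(t)=\sup_{R\ge1}U(t,R)$. Since $\nu\le\alpha$, we have $R^\nu\psi_R(x)\le(1+x)^\nu$, and so
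\begin{equation}\label{UM}
U(t)\le\varrho+M_\lambda(t)\le2\varrho+M_p(t)\qquad\text{for }p\ge\lambda .
\end{equation}

\begin{lem}\label{l:local}
There is $c_0>0$ such that the following holds.
\begin{itemize}
\item[(i)] Let $M\le M(s)$ on $[s,\infty[$, let $R\ge1$, and let $0\le(t-s)U(s,R)\le c_0$. Then
\[
U(t,R)\le2U(s,R)\qquad\text{and}\qquad R^\nu\big(M(s)-M(t)\big)\le2U(s,R)\qquad(t\ge s).
\]
\item[(ii)] For $r>0$ and $t\ge0$,
\[
\int(1+x)^rdm_t\le\exp\Big(C_r\int_0^tU(\tau)\,d\tau\Big)\int(1+x)^rdm_0 .
\]
\item[(iii)] The time $T_p$ is the same for all $p\ge\lambda$ with $M_p(0)<\infty$. For such $p$ we have $0<T_p\le\Tg$, and $U(t)\ge c_0/(T_p-t)$ for $t<T_p$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The bounded function $Z(t)=\sup_{1\le\rho\le R}\rho^\nu(V(t,\rho)+M(s)-M(t))$ dominates both left-hand sides. By \eqref{weak} and \eqref{op1} with $r=\alpha$, it satisfies $Z(t)\le U(s,R)+C\int_s^tZ^2$. The claim follows by comparison with the Riccati equation.

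(ii) By \eqref{weak}, \eqref{op1} and $M(t)\le\varrho$,
\[
\int\chi_R^r\,dm_t\le\int\chi_R^r\,dm_0+C_r\int_0^tU(\tau,R)\int\chi_R^r\,dm_\tau\,d\tau .
\]
We apply Gronwall's inequality, multiply by $R^r$ and let $R\to\infty$.

(iii) By \eqref{UM} and (ii), $M_p$ is bounded on $[0,T]$ if and only if $U$ is. If $M(s)=\varrho$ and $U(s)<\infty$, then letting $R\to\infty$ in (i) shows that $M=\varrho$ and $U\le2U(s)$ on $[s,s+c_0/U(s)]$. Starting from $s=0$ and repeating this argument, we find that $T_p>0$, that $M=\varrho$ on $[0,T_p[$, and that $T_p\ge t+c_0/U(t)$ for $t<T_p$.
\end{proof}

In particular, $M_p(t)\to\infty$ as $t\uparrow T_p$ if $T_p$ is finite. We also need the classical weighted $L^1$ estimate, whose short proof we include.

\begin{lem}\label{l:stab}
Let $f$ and $g$ be weak solutions such that $\int(1+x)^2(f+g)\,dx\le B$ on $[0,T]$. Then $\|f(t)-g(t)\|\le\exp((k_1B+k_2N)t)\,\|f(0)-g(0)\|$ on $[0,T]$.
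\end{lem}

\begin{proof}
Let $u=f-g$ and $w_n(x)=\min\{1+x,n\}$, and test the equation for $u$ with $w_n\operatorname{sign}u$. The coagulation terms contribute at most
\[
\frac12\iint\big(w_n(x+y)-w_n(x)+w_n(y)\big)K(x,y)|u(x)|(f+g)(y)\,dx\,dy\le k_1B\|u\|,
\]
since $w_n$ is subadditive and $K\le k_1(1+x)(1+y)$. By (H3), the fragmentation terms contribute at most $\int S(y)\big(N+(1+y-n)_+\big)|u(y)|\,dy$. We integrate in time, let $n\to\infty$ by dominated convergence, and use Gronwall's inequality.
\end{proof}

\subsection{Gelation}

In the rest of Section~\ref{s:bounded} we take $\gamma=0$. Then $\theta=\nu$ and $e=0$, and $M$ is continuous and non-increasing.

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
(i) For $t<t+h<\Tg$, Lemma~\ref{l:forward} applies with $\delta=0$. Hence
\begin{equation}\label{typeI}
U(t)\le C\Big(1+\frac1{\Tg-t}\Big)\qquad\text{for }t<\Tg .
\end{equation}
By Lemma~\ref{l:local}~(ii), $M_p$ is locally bounded on $[0,\Tg[$ and obeys the stated upper bound. Thus $T_p\ge\Tg$. The opposite inequality and the lower bound follow from Lemma~\ref{l:local}~(iii) and \eqref{UM}.

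(ii) By Lemma~\ref{l:stab}, two weak solutions with the same initial condition coincide up to the smaller of their blow-up times $T_2$. If that time is finite, their common second moment tends to infinity there. So the two blow-up times are equal, and we conclude by (i) and continuity in $L^1$.

(iii) Assume that $M(t_1)=M(t_2)$ with $\Tg\le t_1<t_2$. Let $t_0\le t_1$ be the first time at which $M$ takes this value. Since $M(t_2)<\varrho$, we have $t_0>0$. For small $h$, Theorem~\ref{t:harnack} gives $M(t_0-h)-M(t_0)\le0$, which contradicts the definition of $t_0$. Hence $M$ is strictly decreasing on $[\Tg,\infty[$. If $U(t)$ were finite for some $t\ge\Tg$, then Lemma~\ref{l:local}~(i) with $R\to\infty$ would make $M$ constant on a right neighbourhood of $t$. Therefore $U(t)=\infty$, and $M_\lambda(t)=\infty$ by \eqref{UM}.
\end{proof}

\subsection{Tails}

\begin{proof}[Proof of Theorem~\ref{t:tail}]
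We first compare $G$, $V$ and $U$. Let $0<\varepsilon<1$ and $\varepsilon R\ge1$. We have $\psi_R(x)=\varepsilon^\alpha\psi_{\varepsilon R}(x)$ for $1+x\le\varepsilon R$, and $\psi_\rho\le\varepsilon^{-\alpha}\psi_R$ for $\rho\ge\varepsilon R$. Hence
\begin{align}
G(t,R)&\le V(t,R)\le\varepsilon^\alpha V(t,\varepsilon R)+G(t,\varepsilon R-1),\label{GV}\\
R^\nu V(t,R)&\le U(t,R)\le U(t,\varepsilon R)+\varepsilon^{-\alpha}R^\nu V(t,R).\label{UV}
\end{align}
We claim that, for $0<\sigma<\nu$ and as $R\to\infty$,
\begin{equation}\label{equiv}
U(t,R)\asymp R^\sigma\iff V(t,R)\asymp R^{\sigma-\nu}\iff G(t,R)\asymp R^{\sigma-\nu}.
\end{equation}
For the implications from left to right, we choose $\varepsilon$ so small that the first term on the right of \eqref{UV}, respectively \eqref{GV}, can be absorbed. This is possible since $\sigma>0$ and $\alpha+\sigma-\nu>0$. If $G\asymp R^{\sigma-\nu}$, iterating \eqref{GV} with $\varepsilon=1/2$ gives $V\asymp R^{\sigma-\nu}$. This in turn implies $U\asymp R^\sigma$ by the definition of $U$.

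(i) By Theorem~\ref{t:sharp}~(iii), $M(s)-M(t)>0$. Since $V(s,R)$ and $V(t,R)$ tend to zero, \eqref{b2} and \eqref{b3} show that the norm of $V(\cdot,R)$ in $L^2]s,t[$ is $\asymp R^{-\nu/2}$. We take $L^2$ norms in \eqref{GV} and absorb as above, with $\sigma=\nu/2$, to obtain the same for $G$.

(ii) Let $g(h)=M(t)-M(t+h)>0$ and $\xi(h)=(hg(h))^{-1/\nu}$. The function $\xi$ is continuous and tends to infinity as $h\downarrow0$. For small $h$, Lemma~\ref{l:forward} gives $U(t,\xi(h))\le C/h$. On the other hand, either $hU(t,\xi(h))>c_0$, or Lemma~\ref{l:local}~(i) gives $1/h=\xi(h)^\nu g(h)\le2U(t,\xi(h))$. Thus, without any assumption on $g$,
\begin{equation}\label{scal}
c\le h\,U(t,\xi(h))\le C\qquad\text{for all small }h>0 .
\end{equation}
Put $\sigma=\nu/(1+\kappa)$. Then $g(h)\asymp h^\kappa$ if and only if $\xi(h)^\sigma\asymp1/h$. As $\xi$ takes all large values, \eqref{scal} shows that this is equivalent to $U(t,R)\asymp R^\sigma$. We conclude by \eqref{equiv}.

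(iii) The upper bound follows from Corollary~\ref{c:holder}, since $\Tg>0$ and $M(\Tg)=\varrho$. Let $r=p-1>\nu$. For $\rho\ge R\ge1$ we have $\rho^\nu\psi_\rho(x)\le R^\nu\psi_R(x)+R^{\nu-r}(1+x)^r$, so that
\[
U(t)\le U(t,R)+R^{\nu-r}\int(1+x)^rdm_t .
\]
Take $t=\Tg-h$ with $h$ small. Then $U(t)\ge c_0/h$, and the integral is bounded by a power of $1/h$ by Theorem~\ref{t:sharp}~(i). Hence $U(t,R)\ge c_0/(2h)$ for $R=h^{-n}$ with $n$ fixed and large. For $L\ge1$, Lemma~\ref{l:forward} on $[\Tg-h,\Tg+Lh]$ now yields
\[
\frac{c_0}{2h}\le C\Big(h^{-n\nu}\big(\varrho-M(\Tg+Lh)\big)+\frac1{Lh}+1\Big).
\]
Fixing $L$ large, we get $\varrho-M(\Tg+Lh)\ge ch^{n\nu-1}$ for all small $h$, which gives the lower bound.
\end{proof}

\section{Unbounded selection rates}\label{s:unbounded}

\subsection{Weak compactness}

\begin{lem}\label{l:compact}
Assume that (H1)--(H4) hold, and let $\phi\in X^+\setminus\{0\}$ and $\mu_n\to\mu>0$. Let $K_n$ be symmetric kernels with $0\le K_n\le K$ and $K_n\to K$ pointwise. Let $f_n$ be a weak solution with kernel $K_n$ and initial condition $\mu_n\phi$, and assume that the tails $G_n$ satisfy
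\begin{equation}\label{tight}
\lim_{R\to\infty}\sup_n\int_0^TG_n(t,R)\,dt=0\qquad\text{for all }T>0 .
\end{equation}
Then a subsequence converges, weakly in $L^1$ for every $t\ge0$, to a weak solution with kernel $K$ and initial condition $\mu\phi$.
\end{lem}

\begin{proof}
In \cite[Lemma~2.1 and Section~2.3]{GLW}, a bound in $X$, uniform integrability and equicontinuity in time are derived on each interval $[0,T]$. The derivation uses only the equation, a bound on the mass, the inequality $K_n\le k_1(1+x)(1+y)$, the local boundedness of $S$, (H4), and the domination of the initial data by a fixed element of $X^+$. It therefore applies to $(f_n)$. Hence a subsequence converges weakly in $L^1$, locally uniformly in time, to a function $f\ge0$. This function is locally bounded in $X$, and its mass does not exceed that of $\mu\phi$.

We test the equation for $f_n$ with a bounded function. The coefficients of $f_n(x)f_n(y)$ and $f_n(y)$ in the resulting integrals are bounded by multiples of $(1+x)(1+y)$ and $1+y$, and they converge pointwise. The integrals over $x,y\le R$ thus converge. By \eqref{tight}, the remaining parts are uniformly small for large $R$ after integration in time, and the same is true for $f$. Hence $f$ satisfies the integral equation of Definition~\ref{def}, and is therefore continuous in $L^1$.
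\end{proof}

\begin{cor}\label{c:exist}
Under (H1)--(H4), a weak solution exists for every $f_0\in X^+\setminus\{0\}$.
\end{cor}

\begin{proof}
For large $n$, the kernel $K_n=K\,[(1+x)(1+y)]^{-1/n}$ satisfies (H1) with $\alpha-1/n$, $\beta-1/n$, $k_0/4$ and $k_1$, and $\gamma<\lambda-1-2/n$. A weak solution $f_n$ is given by \cite{GLW}. The exponents converge to admissible values, so the proof of \eqref{b3} gives a constant independent of $n$. This implies \eqref{tight}.
\end{proof}

\subsection{End of gelation}

From now on the coefficients are those of Theorem~\ref{t:fail}. If $f$ is a weak solution and $\ell>0$, then
\begin{equation}\label{rescale}
\ell^{2+\theta}f(\ell x,\ell^{-\gamma}t)
\end{equation}
is a weak solution with initial mass $\ell^\theta\varrho$. Up to the change of time, this scaling preserves $M_{1+\theta}$ and $\sup_{R>0}R^\theta G(\cdot,R)$. For $R>0$ we define
\[
\zeta_R(x)=\min\{x,R\}^\theta,\qquad E(t,R)=\int\zeta_R\,dm_t,\qquad\varepsilon_0=\frac\theta{8(\theta+\eta+2)} .
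\]
A direct computation gives
\begin{equation}\label{Fzeta}
\cF_t[\zeta_R]=8\varepsilon_0\Big(\int_0^Rx^\nu\,dm_t+R^\theta\int_R^\infty x^\gamma\Big(\frac Rx\Big)^{\eta+2}dm_t\Big).
\end{equation}

\begin{lem}\label{l:inv}
If $M$ is non-increasing on $[s,t]$ and $E(s,R)\le\varepsilon_0$, then
\begin{equation}\label{inv}
E(t,R)+R^\theta\big(M(s)-M(t)\big)+\frac12\int_s^t\cF_\tau[\zeta_R]\,d\tau\le E(s,R).
\end{equation}
\end{lem}

\begin{proof}
The integrand of $\cC_\tau[\zeta_R]$ vanishes for $x\ge R$. For $x<R$ it is at most $2x^\nu\zeta_R(y)$. Indeed, if $y\le x$, the difference quotient is at most $x^{\theta-1}$ and $K\le2x^\beta y^\alpha\le2x^{\lambda-\theta}y^\theta$. If $y>x$, then $\zeta_R(x+y)-\zeta_R(x)\le\zeta_R(y)$ and $K/y\le2x^\nu$. By \eqref{Fzeta}, it follows that $\cC_\tau[\zeta_R]\le\frac12\cF_\tau[\zeta_R]$ whenever $E(\tau,R)\le2\varepsilon_0$.

The function $\tau\mapsto E(\tau,R)+R^\theta(M(s)-M(\tau))$ dominates $E(\tau,R)$ and is Lipschitz continuous on $[s,t]$. By \eqref{weak}, its derivative is at most $-\frac12\cF_\tau[\zeta_R]$ as long as its value is at most $2\varepsilon_0$. It therefore never exceeds $\varepsilon_0$, and \eqref{inv} follows.
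\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fail}~(i)]
The last assertion is part of Lemma~\ref{l:mono}. Let $M$ be non-increasing. By \eqref{rescale} we may assume that $\varrho=1$. We show that the smallness of $E$ spreads to all sizes in finite time.

Suppose that $E(s,R)\le\varepsilon_0$. Let $L\ge\max\{1,1/R\}$, $h=L^{\eta+3}R^{-\gamma}$ and $t=s+h$. By \eqref{Fzeta} and \eqref{inv},
\[
\frac1h\int_s^tR^\theta m_\tau(]R,LR])\,d\tau\le\frac{L^{\eta+2}}{4hR^\gamma}=\frac1{4L} .
\]
Since $\psi_{LR}\le\chi_{LR}^\theta\le R^{-\theta}(1+\zeta_R)$, \eqref{inv} also gives $M(s)-M(t)+V(t,LR)\le2R^{-\theta}$. As $h\ge R^{-\gamma}$, we infer from \eqref{b3} that
\[
\frac1h\int_s^tG(\tau,LR)^2d\tau\le CL^{-\theta}R^{-2\theta}.
\]
Consequently there is $\tau\in[s,s+h]$ with $R^\theta G(\tau,R)\le C_2L^{-\theta/2}$. At this time,
\begin{equation}\label{double}
E(\tau,2R)\le E(\tau,R)+R^\theta G(\tau,R)\le E(s,R)+C_2L^{-\theta/2}.
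\end{equation}

Define $R_0$ by $R_0^\theta=\varepsilon_0/2$, so that $E(0,R_0)\le\varepsilon_0/2$. Put $R_j=2^jR_0$ and $L_j=L_0(j+1)^{4/\theta}$, where $L_0\ge1/R_0$ is so large that $C_2\sum_jL_j^{-\theta/2}\le\varepsilon_0/4$. Because $\gamma>0$,
\[
t_\infty:=\sum_{j\ge0}L_j^{\eta+3}R_j^{-\gamma}<\infty .
\]
By induction, \eqref{double} provides times $t_j\le t_\infty$ with $E(t_j,R_j)\le3\varepsilon_0/4$. For $t\ge t_\infty$, Lemma~\ref{l:inv} then gives $E(t,R_j)+R_j^\theta(M(t_\infty)-M(t))\le3\varepsilon_0/4$. Letting $j\to\infty$, we obtain
\begin{equation}\label{eventual}
M(t)=M(t_\infty)\quad\text{and}\quad M_{1+\theta}(t)\le\frac{3\varepsilon_0}4\qquad\text{for }t\ge t_\infty .
\end{equation}
Finally, \eqref{inv} with $s=0$ and $R=R_0$ shows that $R_0^\theta M(t)\ge\frac12\int_0^t\cF_\tau[\zeta_{R_0}]\,d\tau$. This is positive for $t>0$, since $f(\tau)\ne0$ for small $\tau$.
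\end{proof}

\subsection{Blow-up without gelation}

\begin{lem}\label{l:two}
\begin{itemize}
\item[(i)] There is $C_3>0$, independent of $\varrho$, such that every weak solution with $\Tg=\infty$ satisfies $G(t,R)\le C_3R^{-\theta}$ for all $t\ge0$ and $R>0$.
\item[(ii)] If $M_3(0)<\infty$ and $M_{1+\theta}(s)\le\varepsilon_0$ for some $s<T_2$, then $T_2=\infty$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{rescale} we may assume that $\varrho=1$. The bound is then obvious for $R<1$. For $R\ge1$ it follows from Lemma~\ref{l:forward} with $\delta=0$ and $h\to\infty$.

(ii) By Lemma~\ref{l:local}, $M$ is constant and $M_3$ is locally bounded on $[0,T_2[$. By Lemma~\ref{l:inv} with $R\to\infty$, we have $M_{1+\theta}\le\varepsilon_0$ on $[s,T_2[$. We use \eqref{weak} with $\varphi(x)=\min\{x,R\}$ and let $R\to\infty$. Since $K(x,y)\le2x^{1+\gamma}y^\theta$ for $y\le x$, we find, a.e. in $[s,T_2[$,
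\[
M_2'=\iint K\,dm_t\,dm_t-\frac{M_{2+\gamma}}{\eta+3}\le\Big(4M_{1+\theta}-\frac1{\eta+3}\Big)M_{2+\gamma}\le0 .
\]
Thus $M_2$ is bounded on $[0,T_2[$, which forces $T_2=\infty$.
\end{proof}

Part (i) shows in particular that gelation does occur for all large multiples of a given initial condition. We can now complete the proof of Theorem~\ref{t:fail}.

\begin{proof}[Proof of Theorem~\ref{t:fail}~(ii)]
Let $\mathcal A$ be the set of those $\mu>0$ for which there is a weak solution with $f_0=\mu\phi$ and $T_2=\infty$. Such a solution conserves mass by Lemma~\ref{l:local}~(iii). By Corollary~\ref{c:exist} and Lemma~\ref{l:two}~(ii) with $s=0$, the set $\mathcal A$ contains all small $\mu$. By Lemma~\ref{l:two}~(i) with $t=0$, it is bounded.

We claim that $\mathcal A$ is open. Let $\mu\in\mathcal A$ and let $f$ be the corresponding solution. By \eqref{eventual} and \eqref{rescale}, there is $s>0$ with $M_{1+\theta}(s)<\varepsilon_0$. Put $B=1+\sup_{[0,s]}M_2$. For $|\tilde\mu-\mu|<\mu/2$, let $\tilde f$ be a weak solution with initial condition $\tilde\mu\phi$, with moments $\tilde M_p$ and blow-up time $\tilde T_2$.

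Consider an interval $[0,t]\subset[0,s]$ on which $\tilde M_2\le B$. On this interval $\tilde M_3$ is bounded by \eqref{UM} and Lemma~\ref{l:local}~(ii), and $\tilde M_0$ is bounded because $\tilde M_0'\le Nk_2(\tilde M_0+\tilde M_1)$. These bounds do not depend on $t$ or $\tilde\mu$. Lemma~\ref{l:stab} and the Cauchy--Schwarz inequality then give
\begin{equation}\label{close}
\int_0^\infty(1+x)^2|f-\tilde f|(x,\tau)\,dx\le B'|\mu-\tilde\mu|^{1/2}\qquad\text{for }\tau\in[0,t],
\end{equation}
with $B'$ independent of $t$ and $\tilde\mu$. The function $\tilde M_2$ is continuous on $[0,\tilde T_2[$, because $\tilde f$ is continuous in $L^1$ and $\tilde M_3$ is locally bounded there. It tends to infinity at $\tilde T_2$ if this time is finite. For $\tilde\mu$ close to $\mu$, it starts below $B$, and \eqref{close} prevents it from reaching $B$ in $[0,s]$. Hence $\tilde T_2>s$ and, by \eqref{close} again, $\tilde M_{1+\theta}(s)<\varepsilon_0$. By Lemma~\ref{l:two}~(ii), $\tilde\mu\in\mathcal A$, which proves the claim.

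It follows that $\mu_*=\sup\mathcal A$ is positive and finite and does not belong to $\mathcal A$. Choose $\mu_n\in\mathcal A$ with $\mu_n\to\mu_*$, and let $f_n$ be the corresponding solutions. Their tails satisfy $G_n(t,R)\le C_3R^{-\theta}$ for all $n$, $t$ and $R$. By Lemma~\ref{l:compact}, a subsequence converges to a weak solution $f$ with initial condition $\mu_*\phi$. The same tail bound shows that the masses converge at every time, so that $f$ conserves mass and $\Tg=\infty$. Since $\mu_*\notin\mathcal A$, we have $T_2<\infty$.
\end{proof}

\begin{rmkk}
The two theorems part at the term $R^{-\theta}$ in Lemma~\ref{l:forward}. On a time interval without loss of mass, that lemma bounds $R^\nu V(t,R)$ by a multiple of $R^\gamma$, whereas moments propagate when $R^\nu V(t,R)$ is bounded. Theorem~\ref{t:fail}~(ii) shows that this gap cannot be closed for any $\gamma\in\,]0,\lambda-1[$.
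\end{rmkk}

\end{document}
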